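# The exact cost of overlap interfaces in the hierarchical spin glass

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the free-energy cost of an arbitrary block-wise overlap profile in the Gaussian spin glass on the Dyson lattice. The result is rigorous and holds at every temperature and for every decay exponent $1/2<\sigma<1$. The overlap distribution has a thermodynamic limit, and the cost is $N^{2(1-\sigma)}$ times an explicit functional of this limit. For nearby overlaps we obtain the cubic law predicted by Franz, Jörg and Parisi, with its constant. For distant overlaps their integral formula has to be corrected, and overlaps of opposite signs produce an additional term. At low temperature the interface exponent is exactly $2(1-\sigma)$.

## 1. Introduction

An ordered phase resists spatial variations of its order parameter, and the price of such a variation measures its stability. In a spin glass the order parameter is the overlap of two copies of the sample. Franz, Parisi and Virasoro [1] proposed to measure the stiffness of the phase by imposing different overlaps in different regions. Their replica computation was pursued in [2, 3, 4].

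Franz, Jörg and Parisi [5] introduced the hierarchical spin glass as a model in which this computation becomes simple. They assumed continuous replica symmetry breaking (RSB) and used a saddle point in replica space. They predicted that overlaps $q_1,q_2$ in the two halves of a system of $N$ spins have log-probability proportional to $-N^{2(1-\sigma)}p(q)|q_1-q_2|^3$, where $p$ is the overlap density. The related locking of overlaps in weakly coupled systems is discussed in [6].

The first rigorous results on the model concerned its free energy [7]. Recently Franz [8] proved spin-glass order and the spatial homogeneity of typical overlaps. Franz, Parisi and Ricci-Tersenghi [9] proved that the overlap fluctuates at low temperature for all $1/2<\sigma<1$. These works describe typical pairs of configurations. To our knowledge the probability of an interface has remained without rigorous treatment.

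Here we compute this probability to leading exponential order, with no hypothesis on the nature of the phase. The central step is to show that the free energy responds *linearly* to auxiliary fields as strong as the interface itself.

Several tools come from earlier work. Concentration of the disorder conditioned on one configuration, combined with gauge symmetry, is taken from Marinari, Mourrat and Parisi [10], who build on Aronow and Lopatto [11]. The two-replica matrices are those of [12], and the upper bound uses a Guerra–Talagrand interpolation [13]. The lower bound uses Bolthausen's conditioning [14] and orthogonal increments as in [15].

Section 2 defines the model and section 3 states the result. Section 4 collects tools, section 5 derives the linear response, and section 6 derives the interface formula. Section 7 concludes. The appendix proves that the overlap distribution converges.

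## 2. The hierarchical spin glass

We place $N=2^k$ Ising spins on the leaves of a binary tree. A block of level $j$, or of depth $k-j$, consists of the $2^j$ leaves below a vertex. Model I of [5] has Gibbs measure $G\propto e^{\mathcal H}$, with

$$\mathcal H(S)=\beta\sum_{j=1}^k2^{-j\sigma}\sum_{b\text{ of level }j}\ \sum_{i<i'\in b}J^{(j)}_{ii'}S_iS_{i'} \tag{1}$$

and independent standard Gaussian couplings. We fix $\beta>0$ and $1/2<\sigma<1$, and put

$$\theta=2(1-\sigma),\qquad \lambda=\beta^2N^\theta .$$

The overlap of two replicas is $q$, and their overlap in a block $b$ is $q_b$. Brackets denote Gibbs averages and $E$ the disorder average. Limits are for $k\to\infty$.

We use two known results. The first is the homogeneity estimate [8, eq. (14)]:

$$E\langle (q_b-q)^2\rangle=E\langle q_b^2\rangle-E\langle q^2\rangle\le C|b|^{-(1-\sigma)} . \tag{2}$$

The second [9, Theorem 1] is needed only for the corollary below. There are constants $\kappa,C>0$, depending on $\sigma$, such that for all large $\beta$ and $N$

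$$\kappa/\beta\le E\langle q^4\rangle-(E\langle q^2\rangle)^2\le 1-E\langle q^2\rangle\le C/\beta . \tag{3}$$

The appendix proves the following.

**Proposition 1.** *For every even $\nu$, $E\langle q^\nu\rangle$ converges. The limit is unchanged if an independent centered Gaussian field with covariance $o(\lambda)\,q^\nu$ is added to $\mathcal H$.*

Thus the law of $|q|$ converges to a measure $\mu$ on $[0,1]$. We write $q_{EA}$ for the top of its support and $\mathbf q(y)$, $0<y<1$, for its quantile function. We also set

$$x(r)=\mu([0,r]),\qquad \chi(r)=\int_r^1x(t)\,dt,\qquad c=\int q^2\,d\mu .$$

## 3. Interfaces in the hierarchical model

Fix a depth $l$ and call the $2^l$ blocks of this depth *boxes*. The couplings in (1) between boxes $B\ne B'$ have total variance $\lambda w_{BB'}$, where

$$w_{BB'}=4^{-l}\sum_{t=0}^{t(B,B')}4^{\sigma t}$$

and $t(B,B')$ is the depth of the smallest block containing both boxes. For two halves, $w=1/4$.

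Define a symmetric function $\Delta$ by the following formula, for $|a|\le|a'|$:

$$\Delta(a,a')=\iint_{|a|<r<t<|a'|}\min\Big\{x(t)-x(r),\frac{x(t)}2\Big\}\,dr\,dt+\mathbf 1_{\{aa'<0\}}\int_0^{|a|}\!\!\int_0^{|a'|}x(\max(r,t))\,dr\,dt . \tag{4}$$

For a profile $\mathbf a=(a_B)$ let

$$I(\mathbf a)=\sum_{B<B'}w_{BB'}\,\Delta(a_B,a_{B'}). \tag{5}$$

Let $P_k(\mathbf a,\varepsilon)$ be the Gibbs probability, in a given sample, that $|q_B-a_B|\le\varepsilon$ for every box.

**Theorem.** *Suppose $|a_B|\le q_{EA}$ for all $B$. For every $\eta>0$ and all sufficiently small $\varepsilon>0$, with probability tending to one over the disorder,*

$$e^{-\lambda(I(\mathbf a)+\eta)}\le P_k(\mathbf a,\varepsilon)\le e^{-\lambda(I(\mathbf a)-\eta)} . \tag{6}$$

*The upper bound holds for all profiles with values in $[-1,1]$.*

For two halves the log-probability is therefore $-\frac14\beta^2N^\theta\Delta(q_1,q_2)$. There are three regimes.

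*Nearby overlaps.* If $0\le q_1<q_2$ and $x(q_2-)\le2x(q_1)$, then

$$\Delta(q_1,q_2)=\int_{(q_1,q_2)}(q_2-q)(q-q_1)\,\mu(dq). \tag{7}$$

This is the integral found in section 5 of [5]. Suppose the signed overlap has a continuous positive density $p$ near $q>0$. For $q_1,q_2$ close to $q$, the log-probability is then $-\frac1{12}\beta^2p(q)N^\theta|q_1-q_2|^3$ to leading order.

*Distant overlaps.* If $x(q_2-)>2x(q_1)$, the cost is strictly smaller than (7). For example, if $x$ is linear near the origin, $\Delta(0,u)$ is three quarters of (7) for small $u$.

*Opposite overlaps.* Formula (4) gives $\Delta(-a,a)=\int(a^2-q^2)_+\,d\mu$. In a phase with only two states $\mu$ is a point mass, and this cost vanishes at $a=q_{EA}$. A cost of order $N^\theta$ was expected for that case in section 4 of [5].

**Corollary.** *The interface between $q_{EA}$ and $-q_{EA}$ costs a free energy $\frac14\beta N^\theta(q_{EA}^2-c)$ to leading order. The coefficient is positive if and only if $\mu$ is not a point mass. At low temperature the cost lies between two positive multiples of $N^{2(1-\sigma)}$, with constants independent of $\beta$.*

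The last statement follows from (3), since $\mathrm{Var}_\mu(q^2)\le q_{EA}^2-c\le1-c$.

## 4. Generalities on auxiliary fields

In this section $\mathcal H$ is any linear combination of products of spins with independent centered Gaussian coefficients. It is gauge invariant: flipping a spin together with the coefficients containing it changes nothing. We put $s=S/\sqrt N$.

### 4.1 Cascade fields

A *path* is a bounded nondecreasing function $h\ge0$ on $(0,1)$. For paths, $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(0,1)$. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm.

Take $\bar r\ge\sup h$, let $\zeta(r)$ be the Lebesgue measure of $\{h\le r\}$, and solve

$$\partial_r\Phi+\tfrac12\big(\mathrm{tr}\nabla^2\Phi+\zeta|\nabla\Phi|^2\big)=0,\qquad \Phi(\bar r,Y)=\log\sum_Se^{\mathcal H(S)+s\cdot Y}.$$

The free energy $F(h)=E\Phi(0,0)-\bar r/2$ does not depend on $\bar r$. On an interval where $\zeta=y$, the equation replaces $e^\Phi$ by its $L^y$ norm in the Gaussian increment of $Y$. At fixed $N$ all quantities below are continuous in $h$, so it suffices to prove estimates for step paths. We recall three standard descriptions of $F$; see [13, ch. 14], [10, section 2] and [16].

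*Cascade.* One adjoins to $S$ a label drawn from a Ruelle cascade. The branching level $U$ of two labels is uniform on $(0,1)$ under $E\langle\cdot\rangle$, whatever the Hamiltonian. The added field has covariance $h(U)q$, and is compensated by subtracting half its variance. In any Gaussian interpolation, the free energy has derivative $\frac12E\langle\dot{\mathcal C}_{11}-\dot{\mathcal C}_{12}\rangle$, where $\mathcal C$ is the covariance. The first term is absent for compensated fields.

*Diffusion.* Let $dY=\zeta\nabla\Phi\,dr+dW$, with $W$ a Brownian motion and $Y_0=0$. Draw $S$ from the Gibbs measure $G_Y$ in the final field. Let $\mathcal F_r$ be generated by the couplings and by $W$ up to time $r$. Write $m_r$ and $C_r$ for the mean and covariance of $s$ given $\mathcal F_r$, and put

$$K_r=\nabla^2\Phi(r,Y_r),\qquad \Gamma(r)=E|m_r|^2,\qquad \gamma_h=\Gamma\circ h .$$

Itô's formula gives

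$$m_r=\nabla\Phi(r,Y_r),\quad dm_r=K_r\,dW,\quad K_r\succeq\zeta(r)C_r,\quad E\,\mathrm{tr}K_r=1-\zeta(r)\Gamma(r)-\int_{\zeta(r)}^1\gamma_h . \tag{8}$$

Given $U=y$, two replicas are conditionally independent draws given $\mathcal F_{h(y)}$. Hence $E\langle q\mid U\rangle=\gamma_h(U)$, and the $L^2$ gradient of $F$ is $-\gamma_h/2$.

*Variational formula.* Let the field have variance $u(r)^2dr$ and nondecreasing exponent $\zeta(r)$, so that $h(y)=\int u^2\mathbf 1_{\{\zeta<y\}}dr$. Then

$$F(h)-F(0)+\tfrac12\!\int u^2=\max_\pi E\Big[s\cdot\!\int u\,dW+\tfrac12\!\int\zeta u^2\,|E(s|\mathcal F_r)|^2dr-\mathrm{KL}(\pi\|G)\Big]. \tag{9}$$

Here $S$ is drawn from $\pi$, which may depend on $W$ and on the couplings. The maximum is attained at $G_Y$. To obtain (9), insert the Gibbs variational principle into the control formula of [16] and optimize the control, as in [17]. The right side is jointly convex in $(u,\zeta u^2)$ and increasing in $\zeta u^2$.

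### 4.2 Concentration

**Lemma 1.** *Consider the joint law of $S$, the standardized couplings and, if a step path is present, the standardized increments of $Y$ over the steps. Let $f$ be gauge invariant and 1-Lipschitz in these continuous variables. Then $Ee^{t(f-Ef)}\le e^{t^2/2}$. If no path is present, adding independent Gaussian or cascade fields of total variance $v$ changes $Ef$ by at most $2\sqrt v$.*

*Proof.* Let $\zeta$ have jumps $\delta_i$ at times $r_i$. Relative to the Gaussian law, the joint density is

$$\exp\Big(\mathcal H(S)+s\cdot Y_{\bar r}-\sum_i\delta_i\Phi(r_i,Y_{r_i})\Big). \tag{10}$$

By Hölder's inequality each $\Phi$ is convex in the couplings and the field. Given $S$, the law is thus more log-concave than the standard Gaussian, and satisfies the stated bound [18]. By gauge invariance the conditional law of $f$ does not depend on $S$.

An added field $V$ changes the joint law by a relative entropy at most $E\langle V\rangle_{\rm new}-E\log\langle e^V\rangle\le2v$. The entropy inequality gives the second claim. ∎

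From now on the *cut model* is (1) with all couplings between different boxes deleted. An *admissible model* is the cut model plus an independent gauge-invariant Gaussian field of variance $O(\lambda)$, whose law is invariant under tree automorphisms. Model (1) is admissible.

Take $L\ge l$ and $M=2^L$. Up to a term independent of $S$, the couplings of level $k-L$ contribute $\sqrt\Lambda\,X(S)$. Here $\Lambda=\frac12M^{1-\theta}\lambda$, and $X$ has covariance $\mathrm{avg}_b\,q_b^2$, the average being over the blocks of depth $L$. Integration by parts gives $E\langle X\rangle=\sqrt\Lambda(1-E\langle q_b^2\rangle)$.

Apply Lemma 1 to $X$, comparing with the cut model, and use (2). In every admissible model, with any path of size $O(\lambda)$, we obtain

$$\big|E\langle q_b^2\rangle-c\big|\le CM^{-(1-\theta)/2}+o(1). \tag{11}$$

The constant $C$ does not depend on $L$. Since $L$ is arbitrary, Jensen's inequality gives

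$$E\langle q_b^2\rangle\le c+o(1)\quad\text{for blocks of any fixed depth, including } q_b=q. \tag{12}$$

The next lemma is a variant of the concentration estimate of [10].

**Lemma 2.** *In an admissible model, let $h=r_j$ on $((j-1)/n,j/n)$, with $r_0=0$ and $r_j-r_{j-1}\ge\tau$. For blocks of depth $L$,*

$$E\langle q_b^2\rangle\le\|\gamma_h\|^2+3/n+6n\sqrt{M/\tau}.$$

*Proof.* Let $\Pi$ be the projection onto $b$. Put $A_r=M|\Pi m_r|^2$, a submartingale with mean $\Gamma(r)$, and

$$f_j=M\,s\cdot\Pi(Y_{r_{j+1}}-Y_{r_j})/(r_{j+1}-r_j).$$

Lemma 1 gives $\mathrm{Var}f_j\le M/\tau$. Integration by parts in (10) gives

$$E(f_j|\mathcal F_{r_j})=1-\frac1n\sum_{i>j}E(A_{r_i}|\mathcal F_{r_j}).$$

Hence $E(A_{r_{j+1}}|\mathcal F_{r_j})=nE(f_{j+1}-f_j|\mathcal F_{r_j})$ has standard deviation at most $2n\sqrt{M/\tau}$. It follows that

$$(EA_r^2)^{1/2}\le\Gamma(r_{j+1})+2n\sqrt{M/\tau}\qquad(r\le r_j,\ j\le n-2).$$

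By (8), $\int E\|K_r\|^2dr\le1$. For $j\ge2$ there is therefore an $r\in[r_{j-1},r_j)$ with $E\|C_r\|^2\le n^2/\tau$.

The mean of $q_b^2$ for replicas branching at time $r$ is

$$\Gamma_2(r)=M^2E\|\Pi(C_r+m_rm_r^T)\Pi\|^2,$$

which is nondecreasing in $r$. By symmetry between blocks, $M^2E\|\Pi C_r\Pi\|^2\le ME\|C_r\|^2$. Thus

$$\Gamma_2(r_{j-1})^{1/2}\le\Gamma(r_{j+1})+3n\sqrt{M/\tau}\qquad(2\le j\le n-2).$$

Square, sum over $j$, and bound the three remaining values of $\Gamma_2$ by one. ∎

## 5. Derivation of the linear response

**Proposition 2.** *In every admissible model and for every path $h$,*

$$\psi_k(h):=\frac{F(\lambda h)-F(0)}{\lambda}\longrightarrow-\tfrac12(\mathbf q,h).$$

*Moreover, if $F_0$ is the free energy of the cut model and $\bar w=\sum_{B<B'}w_{BB'}$, then model (1) has*

$$F(0)-F_0=\tfrac12\lambda(1-c)\bar w+o(\lambda). \tag{13}$$

*Proof.* The functions $\psi_k$ are Lipschitz in $L^1$. Pass to a subsequence along which they converge to some $\psi$.

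*Step 1: a Lipschitz bound.* By (12), $\|\gamma_{\lambda h}\|^2\le c+o(1)$. Hence, for every $T>0$,

$$|\psi(g)-\psi(h)|\le\frac{\sqrt c}{2}\|g-h\|\le\frac{Tc}4+\frac{\|g-h\|^2}{4T}. \tag{14}$$

*Step 2: supporting planes.* Approximate $h$ by a path $h_0$ with $n$ strictly positive steps, and solve $\dot h_t=\gamma_{\lambda h_t}$ for $0\le t\le T$. The steps do not shrink, since $\gamma$ is nonnegative and nondecreasing. Lemma 2 and (11), with $L$ arbitrarily large, give

$$\frac d{dt}\psi_k(h_t)=-\tfrac12\|\gamma_{\lambda h_t}\|^2\le-\tfrac12(c-3/n)+o(1).$$

Let $k\to\infty$ and then $n\to\infty$. A limit of the time averages of $\gamma$ is a path $p_T\le1$ satisfying

$$\|p_T\|^2\le c,\qquad \psi(h+Tp_T)\le\psi(h)-Tc/2 .$$

Compare an arbitrary path $g$ with $h+Tp_T$ by (14):

$$\psi(g)\le\psi(h)-\tfrac12(p_T,g-h)+\frac{\|g-h\|^2}{4T}-\frac T4\big(c-\|p_T\|^2\big).$$

The choice $g=h$ shows that $\|p_T\|^2=c$. Letting $T\to\infty$, we find for each $h$ a path $p\le1$ with

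$$\|p\|^2=c,\qquad\psi(g)\le\psi(h)-\tfrac12(p,g-h)\quad\text{for all }g. \tag{15}$$

*Step 3: the slope is unique.* Let $p_+$ and $p_-$ satisfy (15), possibly at different points $h$. Let $\zeta_\pm$ be their distribution functions on $[0,1]$, and let $\chi_\pm(r)=\int_r^1\zeta_\pm$. Then

$$1-\int_{\zeta_\pm(r)}^1p_\pm=r\zeta_\pm(r)+\chi_\pm(r)\le1,\qquad\int_0^1\chi_\pm=\frac{1-c}2 .$$

Let $\Psi(u,\zeta)$ be the limit of (9), on $0\le r\le1$ with amplitude $\sqrt{T\lambda}\,u$, divided by $T\lambda$. By (15),

$$\Psi(u,\zeta_\pm)\le\tfrac12\int u^2(r\zeta_\pm+\chi_\pm)\,dr+O(1/T).$$

Now set

$$v=\chi_--\chi_+,\qquad u_\pm=1\pm\frac v2,\qquad\zeta_*=\frac{1+v}2\zeta_++\frac{1-v}2\zeta_- .$$

The function $\zeta_*$ is a distribution function. Indeed $|v|\le1$ and

$$d\zeta_*=\frac{1+v}2d\zeta_++\frac{1-v}2d\zeta_-+\frac12(\zeta_+-\zeta_-)^2dr\ge0 .$$

Also $\zeta_*\le\frac12(\zeta_+u_+^2+\zeta_-u_-^2)$. Convexity and monotonicity of (9) give

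$$\Psi(1,\zeta_*)\le\tfrac12\big[\Psi(u_+,\zeta_+)+\Psi(u_-,\zeta_-)\big]\le\tfrac12\int r\zeta_*+\frac{1-c}4-\frac18\int v^2+O(1/T).$$

The quantile function $p_*$ of $\zeta_*$ has $\|p_*\|^2=1-2\int r\zeta_*$. Applying (14) to $Tp_*$ and $0$ gives the opposite bound

$$\Psi(1,\zeta_*)\ge\tfrac12\int r\zeta_*+\frac{1-c}4 .$$

Letting $T\to\infty$ shows that $v=0$.

So a single path $p$ satisfies (15) for every $h$, and therefore $\psi(h)=-\frac12(p,h)$. The functions $\psi_k$ of two admissible models differ by a bounded amount, uniformly in $h$. Along our subsequence all admissible models thus have the same $p$.

*Step 4: the overlaps follow the field.* Take the path

$$h(y)=\lambda\eta y+\lambda\sum_{j=1}^n\tau_j\mathbf 1_{\{y>y_j\}},\qquad\eta>0,\quad\tau_j\ge0,\quad 0<y_1<\dots<y_n<1. \tag{16}$$

Its exponent $\zeta$ consists of $n+1$ increasing *ramps*, separated by $n$ *plateaus* of lengths $\lambda\tau_j$. Measure time in units of $\lambda$. After division by $\lambda$, (9) is a convex function of $\zeta$ with gradient $\Gamma/2$, and it converges to

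$$\tfrac12\int\Big(1-\int_{\zeta(r)}^1p\Big)dr .$$

On a ramp, $\zeta$ can be varied in both directions. Hence $\Gamma\to p\circ\zeta$ almost everywhere on the ramps, that is, $\gamma_h\to p$. Together with (12) this gives, for blocks of fixed depth,

$$E\langle(q_b-p(U))^2\rangle=E\langle q_b^2\rangle-2(\gamma_h,p)+c\longrightarrow0. \tag{17}$$

Choose all $\tau_j=0$ and switch on the couplings between boxes. Their covariance is $\lambda\sum w_{BB'}q_Bq_{B'}$. Interpolation and (17) give (13), because the cascade field changes free energies by at most $\lambda\eta$ and $\eta$ is arbitrary.

*Step 5: identification.* In the same way, a field with covariance $t\lambda q^\nu$ increases the free energy by $\frac12t\lambda(1-\int p^\nu)+o(\lambda)$. This is the response relation considered in [19]. By convexity in $\sqrt t$, the perturbed model has $E\langle q^\nu\rangle\to\int p^\nu$ for every $t>0$. The same is then true for some sequence $t_k\to0$. Proposition 1 gives $p=\mathbf q$, so the limit does not depend on the subsequence. ∎

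**Lemma 3.** *In (16), let the $y_j$ be continuity points of $\mathbf q$, and put $q_j=\mathbf q(y_j)$. Uniformly on the $j$-th plateau,*

$$E(|m_r|^2-q_j)^2\to0,\qquad E\|C_r\|^2\to0,\qquad E\,\mathrm{tr}K_r\to\chi(q_j).$$

*Furthermore, $\lambda^{-1}E\,\mathrm{KL}(G_Y\|G)\to\frac12\sum_j\tau_j\chi(q_j)+O(\eta)$.*

*Proof.* Step 4, (17) and monotonicity in $r$ show that on the plateau $\Gamma(r)\to q_j$ and $E\|C_r+m_rm_r^T\|^2\to q_j^2$. The last expression is at least $E|m_r|^4+E\|C_r\|^2$, which proves the first two limits.

The third limit follows from (8) and the identity $1-y\mathbf q(y)-\int_y^1\mathbf q=\chi(\mathbf q(y))$.

At the maximizer, the first term of (9) is $\int E\,\mathrm{tr}K_r\,dr$. By Proposition 2, the left side of (9) is $\frac12\int(E\,\mathrm{tr}K_r+\zeta\Gamma)dr+o(\lambda)$. The relative entropy is therefore $\frac12\int E\,\mathrm{tr}K_r\,dr+o(\lambda)$. ∎

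## 6. Derivation of formula (6)

### 6.1 The two-replica matrices

Let $e_a=(1,\mathrm{sgn}\,a)^T$, with $\mathrm{sgn}\,0=1$. For $0\le r\le1$ define

$$\big(D_a(r),y_a(r)\big)=\begin{cases}\big(e_ae_a^T,\ x(r)/2\big)&r<|a|,\\ \big(\mathrm{Id},\ x(r)\big)&r\ge|a|.\end{cases}$$

Then put

$$\hat Q_a=\int_0^1D_a\,dr=\begin{pmatrix}1&a\\a&1\end{pmatrix},\qquad Q_a(y)=\int_0^1D_a(r)\mathbf 1_{\{y_a(r)<y\}}dr .$$

Write $Q:Q'=\mathrm{tr}\,Q^TQ'$. We claim that

$$\hat Q_a:\hat Q_{a'}-\int_0^1Q_a:Q_{a'}\,dy=\iint\max\big(y_a(r),y_{a'}(t)\big)\,D_a(r):D_{a'}(t)\,dr\,dt=2(1-c)-2\Delta(a,a'). \tag{18}$$

The first equality is Fubini's theorem. For the second, take $|a|\le|a'|$ and compare the integrand with $2\max(x(r),x(t))$, whose integral is $2(1-c)$. They differ in two regions only:

- For $|a|<r<t<|a'|$, the integrand is $2\max(x(r),x(t)/2)$.
- For $r<|a|$, $t<|a'|$ and $aa'<0$, the integrand vanishes.

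These are the two terms of (4). In particular $\int\|Q_a\|^2dy=2c+2a^2$.

The function $\Delta$ is convex in each argument. To see this, fix $R=Q_{a'}$ and set

$$g_\pm(z)=\int_{z/2}^1e_{\pm1}^TR\,e_{\pm1}\,dy-\int_z^1\mathrm{tr}R\,dy .$$

The derivative of $\int Q_a:R$ with respect to $a$ is $g_+(x(a))$ for $a>0$ and $-g_-(x(|a|))$ for $a<0$. Both $g_\pm$ are nondecreasing, because $R$ is positive semidefinite and nondecreasing. Moreover $g_+(0)=-g_-(0)$, and $\hat Q_a$ is affine in $a$. This proves convexity.

The same computation shows that $\Delta$ is affine in each argument on the gaps of the symmetrized support of $\mu$. By (4), it vanishes between the two ends of a gap.

### 6.2 Upper bound

Fix $T\ge1$ and a depth $L>l$, with $M=2^L$ blocks $b$. The constants $C$ below do not depend on $T$ or $L$. To use a finite cascade, replace $x$ by step functions converging to it in $L^1$ as $k\to\infty$. This adds $o(1)$ to the estimates.

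Let $\omega$ denote the couplings of levels below $k-L$. A superscript $\omega$ denotes conditional expectation, and a subscript $0$ refers to the cut model. For each of the at most $(N+1)^M$ profiles $\alpha=(\alpha_b)$, let $Z(\alpha)$ be the partition function of two replicas constrained to have $q_b=\alpha_b$ for all $b$. With probability tending to one, the following hold.

**(a)** All the $\log Z(\alpha)$, and the free $\log Z$, are within $o(\lambda)$ of their means given $\omega$. This is Gaussian concentration, since the remaining variance is $O(\lambda)$.

**(b)** We have

$$F^\omega-F_0^\omega=\tfrac12\lambda(1-c)\bar w+o(\lambda),\qquad F_0^\omega(T\lambda\mathbf q)-F_0^\omega=-\tfrac12T\lambda c+o(\lambda).$$

The means are given by Proposition 2. Each difference is an integral, over the amplitude of the added field, of the conditional mean of that field. By Lemma 1 its variance is $O(\lambda)$.

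**(c)** With $\bar X=E\langle X\rangle_0$, we have $E^\omega\langle e^{(X-\bar X)^2/4}\rangle_0\le e^\lambda$. This follows from Lemma 1 and Markov's inequality.

We need only consider profiles with $E^\omega\log Z(\alpha)\ge2F^\omega-\lambda\max I$. For such a profile we interpolate in the constrained system. Multiply the couplings between boxes by $\sqrt{1-t}$, and add a compensated cascade field with covariance

$$tT\lambda\,\mathrm{avg}_b\,Q_{\alpha_b}(U):R_b .$$

Here $R_b$ is the $2\times2$ matrix of overlaps in $b$ between two sampled pairs. Let $\lambda\varphi(t)$ be the free energy given $\omega$, and let $\hat Q_B$ be the average of $\hat Q_{\alpha_b}$ over $b\subset B$. Then

$$\varphi'(t)=-\frac12\sum_{B<B'}w_{BB'}\big[\hat Q_B:\hat Q_{B'}-E^\omega\langle R_B:R_{B'}\rangle\big]-\frac T2\,\mathrm{avg}_b\,E^\omega\langle Q_{\alpha_b}(U):R_b\rangle . \tag{19}$$

*The energy of each replica is unchanged.* Let $V_t$ be the sum of the two interpolating fields. The expected relative entropy of the constrained measure with respect to two free replicas of the cut model is

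$$E^\omega\langle V_t\rangle-E^\omega\log\langle\mathbf 1_\alpha e^{V_t}\rangle_0\le CT\lambda .$$

We used here that both fields have variance at most $CT\lambda$, that $F^\omega\ge F_0^\omega$, and the restriction on $\alpha$. By (c) and the entropy inequality, $|E^\omega\langle X(S^i)\rangle-\bar X|\le C\sqrt{T\lambda}$ for each replica.

On the other hand, integration by parts gives

$$E^\omega\langle X(S^1)+X(S^2)\rangle=\sqrt\Lambda\,\mathrm{avg}_b\big(\|\hat Q_{\alpha_b}\|^2-E^\omega\langle\|R_b\|^2\rangle\big).$$

Put $\Theta=2c+2\,\mathrm{avg}_b\,\alpha_b^2=\mathrm{avg}_b\int\|Q_{\alpha_b}\|^2$. Using (11) for $\bar X$, we obtain

$$\mathrm{avg}_b\,E^\omega\langle\|R_b\|^2\rangle\le\Theta+\delta,\qquad\delta=CT^{1/2}M^{-(1-\theta)/2}+o(1).$$

*The derivative.* Let $\mathcal E^2=\mathrm{avg}_b\,E^\omega\langle\|R_b-Q_{\alpha_b}(U)\|^2\rangle$. The last average in (19) is at most $\Theta+\delta/2-\mathcal E^2/2$. In the first sum, replacing each $R_b$ by $Q_{\alpha_b}(U)$ costs at most $C\mathcal E$. Since $T\mathcal E^2/4-C\mathcal E\ge-C^2/T$, formula (18) gives

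$$\varphi'(t)\ge\sum_{B<B'}w_{BB'}\underset{b\subset B,\,b'\subset B'}{\mathrm{avg}}\Delta(\alpha_b,\alpha_{b'})-(1-c)\bar w-\frac{T\Theta}2-\frac CT-T\delta . \tag{20}$$

By separate convexity, the sum is at least $I(\bar\alpha)$, where $\bar\alpha_B$ is the average of $\alpha_b$ over $b\subset B$.

*The end point.* At $t=1$ the free energy is the logarithm of a nested norm. For each $b$ and each $r\in[0,1]$, the two replicas receive fields of variance $T\lambda\,dr/N$ per spin. For $r<|\alpha_b|$ the fields agree up to sign, and the exponent is $x(r)/2$. Otherwise they are independent, and the exponent is $x(r)$. The compensation is $T\lambda(1+\mathrm{avg}_b\,\alpha_b^2)$.

Drop the constraint, so that the partition function factorizes. For independent fields the norms factorize. For a shared field use $\|ff'\|_{x/2}\le\|f\|_x\|f'\|_x$. The result is a product of two one-replica nested norms, in which every field has exponent $x(r)$.

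These exponents need not be in increasing order. By Minkowski's inequality, moving a larger exponent inward increases a nested norm. After sorting, each factor is the norm associated with the path $T\lambda\mathbf q$. Hence (b) gives

$$\varphi(1)\le\frac{2F_0^\omega}\lambda+T(1-c)-T(1+\mathrm{avg}_b\,\alpha_b^2)+o(1)=\frac{2F_0^\omega}\lambda-\frac{T\Theta}2+o(1).$$

Combining this with (20), (a) and (b), we find, uniformly in $\alpha$,

$$\lambda^{-1}\log\frac{Z(\alpha)}{Z^2}\le-I(\bar\alpha)+\frac CT+T\delta+o(1).$$

Choose $T$ large and then $L$ large, and sum over the polynomially many profiles. Since $I$ is continuous, this proves the upper bound in (6).

### 6.3 Lower bound

We show that, for all $\varepsilon>0$ and $K>0$,

$$\liminf\lambda^{-1}E\log\big(P_k(\mathbf a,\varepsilon)+e^{-K\lambda}\big)\ge-I(\mathbf a). \tag{21}$$

It suffices to treat profiles in which each $|a_B|$ is a value of $\mathbf q$ at a continuity point. These values are dense in the support of $\mu$. A value in a gap is approximated by subdividing the box and assigning the two ends of the gap to the parts in suitable proportions. By section 6.1, the refined profile has the same cost as its box averages.

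Choose such values $q_j=\mathbf q(y_j)$, with $q_1<\dots<q_n$, so that $|a_B|=q_{j(B)}$ for each box. Put $q_0=0$ and $q_{n+1}=1$. Let $\tilde x$ vanish on $[0,q_1)$ and equal the mean of $x$ on each later interval $[q_{j-1},q_j)$. Then $\chi(q_j)=\int_{q_j}^1\tilde x$ for $j\ge1$, and $\tilde x\to x$ in $L^1$ as the $q_j$ become dense in the support. Define

$$D_{B,j}=\int_{q_{j-1}}^{q_j}D_{a_B}(r)\,dr ,$$

and let $y_{B,j}$ be the value of $y_{a_B}$ on this interval, computed with $\tilde x$ in place of $x$.

Normalize the spins in each box to a unit vector $s_B$. The interaction between boxes is

$$V(S)=\sum_{B<B'}\sqrt{\lambda w_{BB'}}\ s_B\cdot J_{BB'}s_{B'},$$

with independent standard Gaussian matrices $J_{BB'}=J_{B'B}^T$. An isolated box is an admissible model of size $2^{k-l}$, so Lemma 3 applies to it. We now construct a trial law for the two replicas.

*The run of a box.* Each box runs two copies of the diffusion associated with a path of the form (16). On ramps $1,\dots,j(B)$ they are driven by the same private Brownian motion, and on later ramps by independent ones. The noise on the plateaus is supplied by the other boxes, as described below. At the end, the two copies draw $s^1$ and $s^2$ independently from their final Gibbs measures. The output is the two-column matrix $\mathbf s_B=(s^1,\mathrm{sgn}(a_B)s^2)$.

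The ramps of all boxes are executed in order of increasing $y_{B,j}$. Ties are broken in a fixed way that respects the order within each box.

*Emitted vectors.* Let $\delta^1,\delta^2$ be the increments of the two martingales $m$ across ramp $j$, including the final draw when $j=n+1$. If $j\le j(B)$, the increments coincide and the box emits $\delta^1$. Otherwise it emits $\delta^1+\delta^2$ and $\delta^1-\delta^2$. Emitted vectors are orthonormalized against all earlier ones from the same box, with an arbitrary choice in degenerate cases. Nothing is emitted if $q_j=q_{j-1}$.

*Inputs.* An input is a standard Gaussian vector $z$ with a deterministic label $v\in\mathbb R^2$, where $|v_1|=|v_2|$. To use it, the box spends a time $\lambda v_1^2$ on its current plateau. It takes a Brownian motion with total increment $\sqrt\lambda|v_1|z$, filled in by a private bridge. This motion drives the two copies, with the signs of $v_1$ and $\mathrm{sgn}(a_B)v_2$ respectively. There are three exceptions:

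- An input with opposite signs that arrives before plateau $j(B)$ waits until that plateau.
- Any other input that arrives before the first ramp waits until plateau 1.
- Inputs that arrive after the last ramp are discarded.

If the inputs are independent, each copy is driven by a standard Brownian motion. The two copies agree until the end of ramp $j(B)$.

*The geometry of a run.* By Lemma 3, the increments of $m$ across plateaus tend to zero in $L^2$. The increment across ramp $j$ has squared norm tending to $q_j-q_{j-1}$.

For $j\ge2$, given the past, this increment is centered. Its covariance is at most $C_r$ at the end of the preceding plateau, and $E\|C_r\|^2\to0$. It is thus asymptotically orthogonal to all earlier increments of both copies. For $j>j(B)$ it is also asymptotically orthogonal to the conditionally independent increment of the other copy.

Consequently the overlap of the output tends to $a_B$ in probability. For each emitted unit vector $u$, the vector $\mathbf s_B^Tu$ converges to a deterministic $\ell_u\in\mathbb R^2$ whose entries have equal modulus. The vectors emitted at ramp $j$ satisfy

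$$\sum_u\ell_u\ell_u^T=D_{B,j}.$$

*Coupling the boxes.* Let $\Pi_B$ be the projection onto the vectors emitted so far by $B$. When $B'$ emits $u$, every other box $B$ receives the input

$$z=(1-\Pi_B)J_{BB'}u+\Pi_B\tilde z,\qquad v=\sqrt{w_{BB'}}\,\ell_u ,$$

where $\tilde z$ is a fresh standard Gaussian vector. The labels, and hence the plateau lengths, are deterministic.

Given the past, $(1-\Pi_B)J_{BB'}(1-\Pi_{B'})$ is a projected standard Gaussian matrix. By induction, all inputs are independent standard Gaussians. They are also independent of the private randomness and of the couplings inside the boxes. The runs of different boxes are therefore independent.

*Energy and entropy.* Each emission removes one term from $(1-\Pi_B)J_{BB'}(1-\Pi_{B'})$. Telescoping gives

$$J_{BB'}=\sum_{u\text{ from }B'}(1-\Pi_B)J_{BB'}uu^T+\sum_{u\text{ from }B}uu^TJ_{BB'}(1-\Pi_{B'})+J^\perp ,$$

with the projections taken at the time of each emission. The remainder $J^\perp$ is centered given all the runs. Replacing the projected vectors by the inputs changes the mean energy by $O(\sqrt\lambda)$, since the projections have bounded rank.

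By independence of the runs, an input with label $v$ contributes $\sqrt\lambda\,E[z\cdot\mathbf s_Bv]+o(\lambda)$ to $E[V(S^1)+V(S^2)]$. Suppose it is used on plateau $j$. Since $E[s\cdot dW]=E\,\mathrm{tr}K_r\,dr$, Lemma 3 evaluates this contribution as $\lambda|v|^2\chi(q_j)+o(\lambda)$. Discarded inputs contribute $o(\lambda)$.

Now condition on all couplings and on all private randomness except the final draws. The output is then sampled successively from the measures $G_Y\otimes G_Y$ of the boxes, each copy having its own final field. The sign change in the output preserves the Gibbs measure of an isolated box. By the chain rule and Lemma 3, the relative entropy with respect to two replicas of the cut model is $\frac12\lambda|v|^2\chi(q_j)$ per input used, plus $O(\eta\lambda)+o(\lambda)$.

The net gain from an input is thus $\frac12\lambda|v|^2\chi(q_j)$. Suppose it arrives when $B$ has completed $i$ ramps. The waiting rules give

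$$|v|^2\chi(q_j)=v^T\Big(\sum_{i'>i}y_{B,i'}D_{B,i'}\Big)v .$$

Indeed, $v$ is either parallel or orthogonal to $e_{a_B}$. In the first case the eigenvalue $2$ of $e_{a_B}e_{a_B}^T$ cancels the factor $1/2$ in $y_{B,i'}$. In the second case only ramps after $j(B)$ contribute.

Summing over the inputs, the total gain is

$$\frac\lambda2\sum_{B<B'}w_{BB'}\sum_{i,i'}\max(y_{B,i},y_{B',i'})\,D_{B,i}:D_{B',i'}+O(\eta\lambda)+o(\lambda).$$

The inner sum is the double integral in (18), computed with $\tilde x$.

Apply the Gibbs variational principle to this trial law, with a penalty $K\lambda$ whenever the profile leaves the prescribed window. The mean penalty is $o(\lambda)$. Let $k\to\infty$, then $\eta\to0$, and then $\tilde x\to x$. The free energy of the penalized pair is at least

$$2F_0+\lambda\big[(1-c)\bar w-I(\mathbf a)\big]+o(\lambda).$$

Subtracting $2F(0)$ and using (13) proves (21).

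Finally, take $K=I(\mathbf a)+1$ and set $\xi_k=\lambda^{-1}\log(P_k+e^{-K\lambda})$, so that $\xi_k\le o(1)$. Given $\eta'>0$, the upper bound shows that $\xi_k\le-I+\eta'$ with probability tending to one when $\varepsilon$ is small. By (21) and Markov's inequality,

$$\limsup\mathbb P(\xi_k<-I-\eta)\le\eta'/\eta .$$

Since $P_k$ increases with $\varepsilon$, this holds for every $\varepsilon>0$ and arbitrarily small $\eta'$. Taking $\eta<1$ gives the lower bound in (6). ∎

## 7. Summary and conclusion

The cost of an overlap profile in the hierarchical spin glass is a sum of pair terms, each determined by the limiting overlap distribution through (4). This establishes the prediction of [5] in the regime $x(q_2-)\le2x(q_1)$, corrects it outside that regime, and extends it to opposite signs and to any number of boxes. The stiffness $q_{EA}^2-c$ is nonzero precisely when replica symmetry is broken, which by [9] is the case at low temperature.

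We have not shown that $\mu$ has a density. Formula (4) holds for any $\mu$, but its cubic form requires one. The diluted model of [5] and the scaling of typical fluctuations of $q_1-q_2$ are also outside the scope of this paper.

## Appendix: convergence of the overlap distribution

We prove Proposition 1 using only Lemma 1 and (2). Below, "converges" means that the quantity has the same limit in model (1) and in the perturbed model. Applying Lemma 1 to the field of a single level shows that the perturbation changes (2) by $o(1)$.

*Local free energies.* Fix a block $D$, and let $J$ be the vector of total pair couplings in (1) between its sites. Let $f$ be a Lipschitz function of the variables $J_{ii'}S_iS_{i'}$. Its average over the $N/|D|$ blocks of this size is gauge invariant, with Lipschitz constant $O(N^{-1/2})$.

Compare with the system in which all levels above $j$ are removed. The removed variance is at most $CN2^{-(1-\theta)j}+o(N)$. By Lemma 1, the mean of $f$ changes by at most $C2^{-(1-\theta)j/2}+o(1)$. Since $j$ is arbitrary, this mean converges. By gauge invariance, the joint law of $J$ and the spins in $D$ converges.

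The conditional law of these spins given $J$ is Lipschitz in $J$, uniformly in $k$, so it converges for every $J$. It determines the gradient of $E(\log Z|J)$. Therefore *differences of $E(\log Z|J)$ between any two values of $J$ converge.*

The vectors $J$ of different blocks are independent. Bessel's inequality and symmetry give $\mathrm{Var}\,E(\langle q^\nu\rangle|J)\le|D|/N$. By the uniform Lipschitz bound,

$$E(\langle q^\nu\rangle|J)-E\langle q^\nu\rangle\to0\quad\text{for every }J. \tag{22}$$

*Removing a few spins.* Fix a block $b$ and $2^{\nu-1}$ auxiliary sites outside it. Let $\langle\cdot\rangle^-$ be the Gibbs average with all interactions of these sites deleted. Take $D$ containing $b$ and the auxiliary sites.

The interactions of the auxiliary sites that are not included in $J$ have total variance at most $C|D|^{\theta-1}+o(1)$. By interpolation, deleting them changes conditional free energies and conditional means of $q^\nu$ by the same order. Since $D$ can be arbitrarily large, (22) implies

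$$E\langle q^\nu\rangle^--E\langle q^\nu\rangle\to0 .$$

*Creating a $\nu$-spin interaction.* We use a decoration transformation [20]. Take $A\subset b$ with $|A|=\nu$, and write $S_A=\prod_{i\in A}S_i$. Index the auxiliary sites by the sign vectors $\epsilon\in\{\pm1\}^A$ with product one. Couple site $\epsilon$ to $i\in A$ with strength $t\epsilon_i$, and set its other couplings to zero. Summing over the auxiliary spins produces the factor

$$\prod_\epsilon\cosh\Big(t\sum_{i\in A}\epsilon_iS_i\Big)=e^{\kappa_0(t)+\kappa(t)S_A}.$$

It has this form because it is invariant under an even number of sign changes. The analytic function $\kappa$ vanishes at $0$ but not identically, since the coefficient of order $\nu$ in the Taylor series of $\log\cosh$ is nonzero.

Comparing with $t=0$ and letting $D$ grow, we see that $E\log(1+\tanh\kappa\,\langle S_A\rangle^-)$ converges for arbitrarily small $\kappa\ne0$. Gauge invariance gives $E\langle S_A\rangle^-=0$. Expanding to second order in $\kappa$, we conclude that $E(\langle S_A\rangle^-)^2$ converges. The average of these quantities over $A$ equals $E\langle q_b^\nu\rangle^-$ up to $O(1/|b|)$.

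It remains to pass from $q_b$ to $q$. The deleted interactions have total variance bounded by a constant depending only on $\nu$, $\beta$ and $\sigma$. Along the interpolation that removes them, integration by parts bounds the derivative of $E\langle(q_b-q)^2\rangle$ by a constant times this same quantity. Gronwall's inequality and (2) give

$$E\langle(q_b-q)^2\rangle^-\le C|b|^{-(1-\sigma)}+o(1).$$

Letting $|b|\to\infty$ shows that $E\langle q^\nu\rangle^-$ converges, and hence so does $E\langle q^\nu\rangle$. ∎
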